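\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\parbf}[1]{\par\medskip\noindent\textbf{#1}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\CP}{\mathbb{C}\mathrm{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mass}{\mathfrak{m}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cosec}{cosec}
\newtheorem*{main}{Main theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{The Fubini--Study metric has no nonnegatively curved polyhedral approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the complex projective plane with the Fubini--Study metric is not a limit of four-dimensional polyhedral spaces with nonnegative curvature. Nothing is assumed about the triangulations or the singular sets. This answers a question of Petrunin.
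\end{abstract}

\section*{Introduction}

\parbf{The problem.}
A Euclidean polyhedral manifold is nonnegatively curved in the sense of Alexandrov if the total angle around each simplex of codimension $2$ is at most $2\pi$. Petrunin \cite{Pet} identified the curvature condition that governs smooth limits of such spaces. It is written $\cosec\ge0$, and it says that the curvature tensor lies in the convex cone generated by the rotations of the curvature tensor of $\Sph^2\times\RR^{m-2}$. Under the strict inequality, he constructed approximations locally, and also globally on stably parallelizable manifolds.

The Fubini--Study metric on $\CP^2$ satisfies $\cosec\ge 0$, but not strictly. Moreover, $\CP^2$ carries nonnegatively curved polyhedral metrics with arbitrarily complicated singular sets. Petrunin asked whether such metrics can approach the Fubini--Study metric \cite[Section 4]{Pet}. The question reappears as \emph{Faceting Fubini--Study} in his recent problem list \cite[Section 8]{Gal}. The answer is no.

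\begin{main}
There is $\eps>0$ such that every compact four-dimensional Euclidean polyhedral space with nonnegative curvature lies at Gromov--Hausdorff distance at least $\eps$ from $\CP^2$ with the Fubini--Study metric.
\end{main}

In particular, the nonstrict bound $\cosec\ge0$ does not guarantee an approximation, even for a simply connected manifold with positive sectional curvature.

\parbf{Earlier work.}
Cheeger's vanishing theorem \cite{Ch} implies that the metrics in question are K\"ahler. Panov \cite{Pan} proved that their singular sets are complex curves, and classified their tangent cones; we use both results. Metrics singular along line arrangements were studied by Couwenberg, Heckman and Looijenga \cite{CHL}, by Panov, and by de Borbon and Panov \cite{dBP1,dBP2}. Our singular curves may have arbitrary degree. They may also have cusps $z^q=w^p$ with $p/q$ close to $1$, since the cones at such points can be almost Euclidean.

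\parbf{About the proof.}
The singular curve of an approximating space looks like a uniform family of complex lines. At an ordinary multiple point, the directions of its branches are in equilibrium. This fails at cusps, but we find a part of the curve that is in equilibrium at most of its own crossings. Blow-ups of this part are measures on complex lines in $\CC^2$; we call them \emph{balanced}.

The central step is a rigidity statement: a balanced measure that is uniform at large scales is exactly uniform. So uniformity passes from each scale to the next. A polyhedral space has a smallest scale, and this is a contradiction.

Several ideas come from elsewhere. Balance is a limit form of the Dunkl condition of \cite{CHL}. The potential in 3.A is a Hermitian analog of the one used by Veselov \cite{Ves}. The second-moment argument in 3.D is Davidson's \cite{Dav}. The test functions in 2.A are those of Bourguignon, Li and Yau \cite{BLY}. The appendices use semiconcave coordinates in the manner of Perelman \cite{Per}. We do not use the convergence of curvature tensors stated in \cite[Appendix B]{Pet}.

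\section{Notation and preliminaries}

\parbf{1.A. The approximating sequence.}
Let $M$ be $\CP^2$ with the Fubini--Study metric, and let $\omega$ be its K\"ahler form. Suppose that spaces $P_k$ as in the theorem converge to $M$. We pass to subsequences without notice. The symbol $o(1)$ refers to $k\to\infty$ unless stated otherwise, and it is uniform over the points of $P_k$.

By \cite[9.8]{BGP}, we can identify $P_k$ with $M$ so that the ratio of the two distance functions tends to $1$ uniformly. In particular, $P_k$ is a triangulated $4$-manifold, hence a PL manifold. By \cite[Proposition 2.3 and Theorem 1.5]{Pan}, it is a complex surface, its metric is K\"ahler, and its singular set $\Gamma_k$ is a complex curve. By \cite{Yau}, this surface is biholomorphic to $\CP^2$.

The angle around a component $D$ of $\Gamma_k$ is written $2\pi(1-a_D)$; we call $a_D>0$ the \emph{weight} of $D$. Singular points of $\Gamma_k$ are called \emph{vertices}. Away from the vertices, $D$ is flat and totally geodesic.

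The K\"ahler form $\omega_k$ is a bounded closed form on $M$. Its class is $c_k[\omega]$, and $c_k^2\to1$ because the volumes converge. Conjugating the complex structure if necessary, assume that $c_k\to1$. Since $\omega$ is self-dual and $|\omega_k|\to|\omega|$, we get $\omega_k\to\omega$ in $L^2$.

\parbf{1.B. Directions and charts.}
Since $M$ is smooth, angles converge uniformly \cite[\S9]{BGP}. Thus to each unit tangent vector $\xi$ of $P_k$ at $x$ we can assign a unit vector $\bar\xi\in T_xM$. The map $\xi\mapsto\bar\xi$ is an $o(1)$-isometry between the spaces of directions. It preserves the derivatives of $\dist_q$ up to $o(1)$, away from $q$ and its cut locus in $M$.

Fix $o\in M$ and an orthonormal basis $v_1,v_2=Jv_1,v_3,v_4=Jv_3$ of $T_oM$. Put $q_j^\pm=\exp_o(\pm v_j/10)$, and define on $P_k$
\[f_j=\dist_{q_j^-},\qquad \Phi=(f_1+if_2,\,f_3+if_4),\qquad E=\sum_j(\dist_{q_j^+}+\dist_{q_j^-}).\]
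Each tangent cone of $P_k$ has an isometric flow $e^{tJ}$, generated by $J$ applied to the radial field. Given $\eps>0$, there is $r\in(0,\eps)$ such that the following hold on $B(o,r)$ for large $k$.
\begin{itemize}
\item[(a)] $\Phi$ is a $(1+\eps)$-bi-Lipschitz chart, and $E$ is $\eps$-Lipschitz.
\item[(b)] $(E\pm f_j)''\le C$ along unit-speed local geodesics, for a universal $C$.
\item[(c)] $|d\Phi(e^{tJ}\xi)-e^{it}d\Phi(\xi)|\le\eps$ for unit vectors $\xi$ and $|t|\le2\pi$.
\end{itemize}
Property (a) is standard \cite[\S9]{BGP}. Property (b) holds because $E\pm f_j$ is a sum of distance functions. Property (c) is proved in Appendix A.

Let $n(\xi)$ be the complex line spanned by $\bar\xi$. We identify $\mathrm P(T_xM)$ with the unit sphere $\Sph^2\subset\RR^3$, so that
\[s(n,n')=\tfrac12(1-n\cdot n')\]
is the squared sine of the angle between two complex lines. By (c), a smooth point $x$ of $\Gamma_k$ has a direction $n(x)$, well defined up to $o(1)$.

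\parbf{1.C. Vertices.}
Let $\beta$ be a branch of $\Gamma_k$ at a vertex, with weight $a_\beta$ and multiplicity $m_\beta$. Its unit tangent vectors form an orbit of $e^{tJ}$. Take the invariant measure of mass $m_\beta$ on this orbit, and let $\nu_\beta$ be its image in $\Sph^2$ under $n$.

\begin{lemma}\label{vertex}
The orbit of $\beta$ has length $(2\pi+o(1))\,m_\beta$. Each vertex is of one of two kinds.
\begin{itemize}
\item \emph{Ordinary:} all branches are smooth, and $\bigl|\sum a_\beta\int n\,d\nu_\beta\bigr|\le o(1)\sum a_\beta$.
\item \emph{Twisted:} there is an axis of $\Sph^2$ such that each $\nu_\beta/m_\beta$ is weakly $o(1)$-close to the uniform measure on a circle of latitude. For a smooth branch this circle is a pole. The multiplicities of the other branches tend to infinity.
\end{itemize}
\end{lemma}

\begin{proof}
By \cite[Theorems 1.7 and 1.8]{Pan}, the tangent cone is either a product of two $2$-cones, or has a type $(p,q,\alpha)$ with coprime $p\le q$. In the second case the flow is periodic. The two coordinate axes meet the unit sphere in orbits of lengths $2\pi\alpha/p$ and $2\pi\alpha/q$. All other orbits have length $2\pi\alpha$ and lie on curves $cz^q=w^p$, of multiplicity $p$. The orbit space of the unit sphere is a $2$-sphere of curvature $4$ with conical points, and its area is $\pi\alpha/(pq)$.

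One conical angle is at most $2\pi/q$, so Bishop's inequality gives $\alpha\le p$. The volume $2\pi^2\alpha^2/(pq)$ of the unit sphere tends to $2\pi^2$. Hence $\alpha/p\to1$ and $p/q\to1$. This gives the lengths, and shows that either $p=q=1$ or $p\to\infty$.

Suppose $p=q=1$. The conical angles of the orbit space are $2\pi(1-a_\beta)$, and $\sum a_\beta=2(1-\alpha)\to0$. Develop the shortest paths from a generic point to the conical points onto the round sphere, and denote their ends by $\tilde n_\beta$. The rotations by $2\pi a_\beta$ about $\tilde n_\beta$, taken in cyclic order, have trivial product. So $|\sum a_\beta\tilde n_\beta|\le C(\sum a_\beta)^2$. The map $n$ induces an $o(1)$-isometry of the orbit space to $\CP^1$. Therefore, after an isometry, the points $\tilde n_\beta$ are $o(1)$-close to the directions of the branches. The vertex is ordinary.

In the remaining cases, take an equivariant limit of the unit spheres \cite{FY}. The closures of the flows converge to a closed connected abelian group that contains the Hopf circle. The areas of the orbit spaces tend to zero, so this group is not the Hopf circle. Thus it is a maximal torus of $\mathrm U(2)$, and the invariant measures on orbits converge to invariant measures on its orbits. An orbit of length close to $2\pi$ converges to a Hopf circle by (c), and the only invariant Hopf circles are the two poles. The vertex is twisted.
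\end{proof}

\parbf{1.D. Families and their crossings.}
A \emph{family} is a sum $\sum b_D D$ of components of $\Gamma_k$ with coefficients $b_D\ge0$. Its \emph{mass} is $\sum b_D\deg D$. Its \emph{area measure} is the image of $\sum b_D\area_D$ under $x\mapsto(x,n(x))$. For a vertex $p$, put
\[\nu_p=\sum_\beta b_\beta\nu_\beta,\qquad y_p=\sum_\beta b_\beta m_\beta,\qquad e_p=y_p^2-\sum_\beta b_\beta^2m_\beta.\]
For families with masses $\mass,\mass'$ and no common component, B\'ezout's theorem and the genus formula give
\begin{equation}\label{bezout}
\sum_p y_py_p'\le\mass\mass',\qquad \sum_pe_p\le\mass^2.
\end{equation}

To \emph{blow up} a sequence of families, choose $x_k\to o$ and $r_k\to0$, use the coordinates $(\Phi-\Phi(x_k))/r_k$, and multiply the coefficients by $r_k^{-2}$. The area measure and the numbers $e_p$ are then multiplied by $r_k^{-4}$, as volume is. From now on, a \emph{line} is a complex line in $M$ or in $\CC^2$.

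\begin{lemma}\label{limit}
Consider families of bounded mass, or blow-ups with locally bounded area measures. Any weak limit of their area measures has the form $\int\area_L\,d\mu(L)$ for a measure $\mu$ on lines.
\end{lemma}

In this situation we say that the families converge to $\mu$.

\begin{proof}
By (a) and (b), the derivative of $\Phi$ varies by at most $C\eps$ along a local geodesic of length at most $r$. So local geodesics converge, together with their directions, to unit-speed $C^1$ curves. A limit curve inherits the inequalities $(\dist_q^2)''\le2$, so it is a geodesic.

The Liouville measure of a component $D$ is invariant under the geodesic flow and under rotations. Hence its limit, a measure on unit tangent vectors, is invariant under the geodesic flow and under $e^{tJ}$. Such a measure is a mixture of the Liouville measures of lines.
\end{proof}

\begin{lemma}[Crossing lemma]\label{cross}
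Suppose two sequences of families, possibly equal, converge to $\mu$ and $\mu'$. If $G(x,n,n')$ is continuous with compact support in $\{n\ne n'\}$, then
\[\sum_p\iint G(p,n,n')\,d\nu_p\,d\nu_p'\ \longrightarrow\ \iint G(L\cap L',n_L,n_{L'})\,d\mu(L)\,d\mu'(L').\]
\end{lemma}

Equal and parallel lines contribute zero to the right side. The proof is in Appendix B.

\parbf{1.E. Balanced measures.}
A locally finite measure $\mu$ on lines in $\CC^2$ is \emph{balanced} if
\[\int\varphi(L\cap L')\;n_L\times n_{L'}\;d\mu(L')=0\]
for every $L\in\supp\mu$ and $\varphi\in C_c(\CC^2)$. The integral is continuous in $L$, so it is enough to check this for $\mu$-almost every $L$.

For a measure $\sigma$ on $\Sph^2$, let $\mu_\sigma$ be the translation-invariant measure on lines with area measure $dx\,d\sigma(n)$. Its crossings are distributed as $s(n,n')\,dx\,d\sigma(n)\,d\sigma(n')$. Call $\sigma$ a \emph{design} if it annihilates the spherical harmonics of degrees $1$ and $2$.

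If $\mu_\sigma$ is balanced, then every point of $\supp\sigma$ is critical for the function $\int s(\cdot,n')^2d\sigma(n')$. This function is the restriction of a quadratic polynomial, and it is constant exactly when $\sigma$ is a design. By compactness in the space of such polynomials, we get the following.

\begin{lemma}\label{design}
Let $\sigma_0\ne0$ be absolutely continuous. If $\sigma$ is weakly close enough to $\sigma_0$ and $\mu_\sigma$ is balanced, then $\sigma$ is a design.
\end{lemma}

Fix an absolutely continuous design $\sigma_0\ne0$ and a small $\delta>0$, and put $\mu_0=\mu_{\sigma_0}$. To \emph{rescale at $(y,R)$} means to apply $x\mapsto(x-y)/R$ and multiply area measures by $R^{-4}$. The \emph{deviation} at $(y,R)$ is the supremum of the integrals of $1$-Lipschitz functions supported in $B(0,1/\delta)\times\Sph^2$ against the rescaled area measure minus $dx\,d\sigma_0$. A family, or a measure on lines, is \emph{flat} at $(y,R)$ if this deviation is at most $\delta$.

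\begin{prop}[Rigidity]\label{rigid}
Let $\delta$ be small enough. Suppose that, for a sequence of powers of two $K\to\infty$, the measure $\mu_K$ is balanced and is flat at $(y,R)$ whenever $R\in\{2,4,8,\dots\}$ and $|y|\le KR/2$.

Then, along a subsequence, the rescalings of $\mu_K$ at $(0,K)$ converge to $\mu_\sigma$ for a design $\sigma$. If $\sigma=\sigma_0$, then $\mu_K\to\mu_0$ along this subsequence.
\end{prop}

The proof occupies Section 3.

\section{Proof of the main theorem}

\parbf{2.A. The singular curve is equidistributed.}
We regard $\Gamma_k$ as the family $\sum a_DD$. Its mass is $3$, since it represents the first Chern class \cite[Theorem 1.11]{Pan}.

\begin{prop}\label{equi}
The families $\Gamma_k$ converge to a unitarily invariant measure.
\end{prop}

\begin{proof}
View $M$ as the set of rank-one orthogonal projections of $\CC^3$. The entries of $\mathrm{id}_M-I/3$ are first eigenfunctions of $M$. By \cite{BLY}, there is a biholomorphism $\pi_k\colon P_k\to M$ with mean value $I/3$. It is Lipschitz, because the holomorphic coordinates on tangent cones are homogeneous of degrees at least $1$. Its energy $\int|d\pi_k|^2=2\int\pi_k^*\omega\wedge\omega_k$ tends to the energy of $\mathrm{id}_M$.

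Let $\pi_\infty$ be a weak limit in $W^{1,2}$. It has mean value $I/3$ and the same $L^2$-norm as $\mathrm{id}_M$. By the variational principle for the first eigenvalue, no energy is lost, and the entries of $\pi_\infty-I/3$ are eigenfunctions. So the convergence is strong and $\pi_\infty$ is smooth. The energy identity passes to the limit, hence $\pi_\infty$ is holomorphic of degree one. A projective transformation with mean value $I/3$ is unitary, as its singular value decomposition shows.

Thus $u_k=\log\operatorname{Jac}\pi_k$ tends to $0$ in measure. By the Poincar\'e--Lelong formula,
\[\Delta u_k=c\sum a_D\area_D-c'|d\pi_k|^2\]
weakly on $P_k$, with universal $c,c'>0$. The right side has bounded total variation, and the metric tensors converge uniformly. By duality with the $W^{1,q}$ estimate for $q>4$, the gradients $\nabla u_k$ are bounded in $L^p$ for $1<p<4/3$. Hence they tend to zero weakly, and $\sum a_D\area_D$ tends to a multiple of the volume.

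The Radon transform over lines is a bijection between smooth functions on $M$ and on the dual plane \cite{Hel}. So a measure on lines is determined by the measure $\int\area_L\,d\mu$ on $M$, and the statement follows.
\end{proof}

\parbf{2.B. A part of the curve in equilibrium.}
The next lemma says that large pencils account for few crossings.

\begin{lemma}\label{pencil}
Suppose families converge to a measure with bounded density on the dual plane. The following hold with $C$ depending only on the bound.
\begin{itemize}
\item[(i)] For each $\theta>0$, we have $\sum_p\bigl(e_p-\nu_p\otimes\nu_p\{|n-n'|\ge\theta\}\bigr)\le C\theta^4+o(1)$. For large $k$, all terms are nonnegative.
\item[(ii)] At each vertex select some branches, and let $x_p$ be the sum of $b_\beta m_\beta$ over them. If $b_\beta\le x_p/N$ for each selected branch, with $N$ large and fixed, then $\sum_p x_p^2\le C/N+o(1)$.
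\end{itemize}
\end{lemma}

\begin{proof}
The pairs of lines that meet at an angle at most $\theta$ have measure $O(\theta^4)$. So the inequality in (i) follows from \eqref{bezout} and the crossing lemma.

The term of $p$ equals $\nu_p\otimes\nu_p\{|n-n'|<\theta\}-\sum b_\beta^2m_\beta$. Any measure $\nu$ on $\Sph^2$ satisfies $\nu\otimes\nu\{|n-n'|<\theta\}\ge c\,\theta^2\nu(\Sph^2)^2$. A branch is either smooth, with an almost constant direction, or of large multiplicity. So each branch, and each pair of distinct branches, makes a nonnegative contribution. Keeping only the selected ones, we get
\[(c\,\theta^2-1/N)\sum x_p^2\le C\theta^4+o(1).\]
Take $\theta^2=2/(cN)$.
\end{proof}

\begin{prop}\label{select}
There are families $\mathcal B_k$ of mass $1$ that converge to a measure with bounded density, and a division of the vertices into good and bad, such that
\[\Bigl|\int n\,d\nu_p\Bigr|\le o(1)\,y_p\quad\text{for good }p,\qquad \sum_{\text{bad }p}e_p\to0.\]
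\end{prop}

\begin{proof}
By a diagonal argument, it suffices to make both errors at most a given $\eta>0$, with a density bound independent of $\eta$.

We take the part $\mathcal B$ of $\Gamma_k$ with weights in an interval $[w',w]$, where $w/w'$ is independent of $k$. At the end we divide it by its mass $\mass$. Until then, $y_p$ and $e_p$ refer to $\mathcal B$ itself. Let $h_p$ and $l_p$ be the analogs of $y_p$ for the heavier and the lighter components. For small $\tau>0$ and large $k$, we will arrange the following.
\begin{itemize}
\item[(1)] $\mathcal B/\mass$ converges to a measure whose density is bounded independently of $\tau$ and $\eta$.
\item[(2)] The heavier components have total degree at most $2\tau\mass/w$.
\item[(3)] The sum of $y_p^2$ over the vertices with $l_p>\eta y_p/2$ is at most $C_\eta\tau\mass^2$.
\end{itemize}

Assume these. Call $p$ good if it is ordinary, $h_p=0$, and $l_p\le\eta y_p/2$. Lemma~\ref{vertex} gives the required bound at good vertices. Choose a large $N$. The vertices with $y_p\ge Nw$ contribute at most $(C/N+o(1))\mass^2$ to $\sum e_p$, by Lemma~\ref{pencil}. They include all vertices at which $\mathcal B$ has a singular branch. At the other twisted vertices, the branches of $\mathcal B$ are almost parallel or almost orthogonal. These contribute $o(\mass^2)$, by Lemma~\ref{pencil}(i) and the crossing lemma. By (2) and \eqref{bezout}, the vertices with $y_p<Nw$ and $h_p>0$ contribute at most $2N\tau\mass^2$. The remaining bad vertices are covered by (3). So it is enough to choose $N$ and then $\tau$.

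It remains to find the interval.

\medskip\noindent\emph{Case 1: for some $w_0=w_0(k)$, the components with weights in $[w_0,2w_0]$ have mass bounded away from zero.}
The distribution of mass with respect to $\log(a_D/w_0)$ converges vaguely to a finite nonzero measure on $\RR$. Take $[w',w]=[w_0/A,Aw_0]$ with $A$ large. Then $\mass$ is bounded below, and Proposition~\ref{equi} gives (1). The sum of $(w/a_D)\,a_D\deg D$ over $a_D>w$ is small for large $A$, which gives (2).

Split $l_p=l_p'+l_p''$, where $l_p''$ comes from the weights below $w_0/A^2$. The components counted in $l_p'$ have small mass, so $\sum y_pl_p'$ is small by \eqref{bezout}. If $y_p>0$ and $l_p''>\eta y_p/4$, then each weight counted in $l_p''$ is at most $4l_p''/(\eta A)$. Lemma~\ref{pencil}, applied to $\Gamma_k$, shows that the sum of $(l_p'')^2$ over these vertices is small. This gives (3).

\medskip\noindent\emph{Case 2: the mass carried by the weights in $[w_0,2w_0]$ tends to zero, uniformly in $w_0$.}
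Let $\mass(t)$ be the mass of the components with weights at most $t$. Choose $w$ that maximizes $\mass(w)\,w^{-\tau}$. Then
\[\mass(tw)\le t^\tau\mass(w)\quad\text{for all }t>0.\]
Put $w'=\tau^{1/\tau}w$. The lighter components have mass at most $\tau\mass(w)$, so (3) follows from \eqref{bezout}. The heavier components have total degree
\[\frac1w\int_1^\infty\frac{\mass(tw)-\mass(w)}{t^2}\,dt\le\frac{\tau}{1-\tau}\cdot\frac{\mass(w)}w,\]
which gives (2). To get (1), we show that the limit $\mu$ of $\mathcal B/\mass$ is unitarily invariant.

Let $a_p$ be the sum of all weights at an ordinary vertex $p$. We claim that $\sum a_p^2\to0$. Fix a large $A$, and let $a$ be the largest weight at $p$. Consider first the vertices where the weights below $a/A$ add up to at least $a_p/4$. By Lemma~\ref{pencil}, they contribute at most $C/A+o(1)$. Lemma~\ref{vertex} gives $a\le(\frac12+o(1))a_p$. So at any other ordinary vertex, $a_p^2\le C\sum a_\beta a_{\beta'}$, where the sum runs over distinct branches whose weights differ by a factor at most $A$. By B\'ezout's theorem and the assumption of this case, the total of these sums tends to zero. The claim follows.

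In this case $\mass\to0$, hence $\mass(w/\mass)\le2\mass^{1-\tau}\to0$. So the part $\mathcal H$ of $\Gamma_k$ with weights above $w/\mass$ has the same limit as $\Gamma_k$. Its total degree is at most $3\mass/w$. Summing over the vertices on $\mathcal H$ and using \eqref{bezout}, we get
\[\sum y_p^2\le\mass^2+w\sum y_p\le4\mass^2.\]
By the claim and the Cauchy--Schwarz inequality, the crossings of $\mathcal B/\mass$ with $\mathcal H$ at ordinary vertices have total weight $o(1)$. The same holds for the crossings with singular branches of $\mathcal H$, by Lemma~\ref{pencil}(ii).

All other crossings occur at twisted vertices, with a smooth branch of $\mathcal H$. There $\nu_p$ is almost invariant under the rotations of $\Sph^2$ about the direction of this branch. By the crossing lemma, for almost every line $L$, the measure $\mu$ is invariant under the unitary transformations that fix $L$ pointwise. These generate a dense subgroup of $\mathrm{PU}(3)$, so $\mu$ is invariant.
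\end{proof}

\parbf{2.C. Descent.}
The area measures of $\mathcal B_k$ converge to $d\sigma_x(n)\,dx$, where each $\sigma_x$ has bounded density. Let $o$ be a Lebesgue point of $x\mapsto\sigma_x\in L^1(\Sph^2)$ with nonzero value $\sigma_0$. Blow up at $o$ so slowly that the families converge to $\mu_0=\mu_{\sigma_0}$, while the measures
\[\mathfrak b_k=\sum_{\text{bad }p}e_p\delta_p\]
still have total mass $o(1)$. We work in these coordinates.

Consider this blow-up, or any further one with locally bounded area measures. At a good vertex $\iint s\,d\nu_p\,d\nu_p=(\frac12+o(1))y_p^2$. So the pairs with $s\ge\frac14$ carry a definite fraction of $y_p^2$, and the crossing lemma shows that $\sum_{\text{good}}y_p^2\delta_p$ is locally bounded.

Suppose also that $\mathfrak b_k\to0$ locally in this blow-up. Then the crossing lemma holds for the sum over good vertices, for every continuous compactly supported $G$ that vanishes when $n=n'$. Taking $G=\varphi(x,n)\,n\times n'$, we see that \emph{the limit is balanced}. In particular, $\sigma_0$ is a design by Lemma~\ref{design}. Fix $\delta$ as in Proposition~\ref{rigid}.

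We need a quantity that is additive over cubes and recognizes $\sigma_0$. Choose functions $g_j$ in the unit ball of $C^3(\Sph^2)$ whose span is dense in $C(\Sph^2)$. Spherical harmonics of degrees $1$ and $2$ realize every $2$-jet at a point. So there are combinations $Y_{n'}$ of these harmonics, continuous in $n'$, such that
\[\sum_j2^{-j}g_j(n)g_j(n')-Y_{n'}(n)=s(n,n')\,G(n,n'),\]
where $G$ is continuous and vanishes on the diagonal. Define a signed measure on the coordinate domain by
\begin{align*}
\lambda_k={}&\sum_{\text{good }p}\Bigl(\iint G\,d\nu_p\,d\nu_p\Bigr)\delta_p
-2\sum_j2^{-j}\sigma_0(g_j)\,g_j(n(x))\sum_Db_D\area_D\\
&+\sum_j2^{-j}\sigma_0(g_j)^2\,dx.
\end{align*}
It rescales like volume. If a blow-up converges to $\mu_\sigma$ with $\sigma$ a design, and $\mathfrak b_k\to0$ in it, then
\begin{equation}\label{lambda}
\frac{\lambda_k(Q)}{|Q|}\to\sum_j2^{-j}\bigl(\sigma(g_j)-\sigma_0(g_j)\bigr)^2
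\end{equation}
for any convergent sequence of unit cubes $Q$ in the rescaled coordinates. Here we use that the limits of the total variations are absolutely continuous. In particular, $\lambda_k(Q_0)\to0$ for $Q_0=[0,1)^4$.

Fix a large power of two $K$. Call a dyadic cube $Q\subset Q_0$ with side $r$ \emph{irregular} if $\mathcal B_k$ is not flat at $(y,r/K)$ for some $y\in3Q$. For fixed $k$, all sufficiently small cubes are irregular: after rescaling, the family either misses the unit ball or has a huge area measure in the doubled ball. So the maximal irregular cubes partition $Q_0$. Their sides tend to zero as $k\to\infty$.

The ancestors of a maximal irregular cube $Q$ are regular. Hence blow-ups at the scale of $Q$ have locally bounded area measures, and $\lambda_k(Q)\ge-C|Q|$. Since $\lambda_k(Q_0)\to0$, the maximal irregular cubes with
\begin{equation}\label{small}
\lambda_k(Q)\le|Q|/K
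\end{equation}
have total volume bounded below independently of $k$. By the Hardy--Littlewood inequality, one of them contains a point where the maximal function of $\mathfrak b_k$ is $o(1)$.

Choose this cube, rescale at the corresponding pair $(y,r/K)$, and let $k\to\infty$. The limit $\mu_K$ is balanced. Its deviation at $(0,1)$ is at least $\delta$. Since all ancestors are regular, it satisfies the flatness assumption of Proposition~\ref{rigid}.

Now let $K\to\infty$. The rescalings of $\mu_K$ at $(0,K)$ converge to $\mu_\sigma$ for a design $\sigma$. Applying \eqref{lambda} and \eqref{small} to a diagonal sequence, we get $\sigma=\sigma_0$. So $\mu_K\to\mu_0$, which contradicts the lower bound on the deviation. \qed

\section{Rigidity of balanced measures}

Here we prove Proposition~\ref{rigid}. Multiplying all measures by a constant, assume that $\pi\sigma_0(\Sph^2)=6$.

Write a line as $\{\ell=0\}$, where $\ell$ is complex affine and $|\ell|$ is the distance to the line. Let $\Pi_L$ be the orthogonal projection to the normal direction of $L$. In unitary coordinates $(z,w)$ with $L=\{w=0\}$, the balance condition reads
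\begin{equation}\label{bal}
\int\ell_z\overline{\ell_w}\;\delta_{L\cap L'}\,d\mu(L')=0,\qquad L'=\{\ell=0\}.
\end{equation}
A \emph{crossing} of $\mu$ is a common point of two distinct lines of $\supp\mu$. A vector field $U$ is \emph{tangent} if $\Pi_LU=0$ along each $L\in\supp\mu$. Tangent fields vanish at crossings.

We take $\delta$ so small that Lemma~\ref{design} applies when $\mu_\sigma$ is flat. We also require that, for a measure flat at $(0,1)$, every polynomial of degree at most $4$ is bounded on the unit ball by a constant times its supremum over the crossings in this ball. One more requirement appears in 3.B.

\parbf{3.A. The potential.}
Let $\mu=\mu_K$. The lines that meet $B_R=B(0,R)$ have measure $O(R^2)$ for $R\ge1$. Put
\[\Psi=\int\bigl(|\ell|^2\log|\ell|^2-T_L\bigr)\,d\mu(L),\qquad V=(\Psi_{\bar z},\Psi_{\bar w}).\]
Here $T_L$ is the Taylor polynomial of degree $4$ of the first term at the origin, multiplied by a continuous cutoff that equals $0$ for $|\ell(0)|\le1$ and $1$ for $|\ell(0)|\ge2$. The fifth derivatives of the integrand are $O(|\ell|^{-3})$. So the integral converges, $V$ is continuous, and $V=O(|x|^3\log|x|)$ at infinity. As distributions,
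\begin{equation}\label{four}
\Psi_{ij\bar k\bar l}=\pi\int\ell_i\ell_j\overline{\ell_k\ell_l}\,\area_L\,d\mu.
\end{equation}

Suppose $\mu$ is flat at $(y,2^jR)$ for all $j\ge0$. On $B(y,R)$, the function $\Psi$ is the integral of $|\ell|^2\log|\ell/R|^2$ over the lines that meet $B(y,2R)$, plus a smooth function with fifth derivatives $O(1/R)$. Therefore
\begin{equation}\label{local}
V=\text{cubic polynomial}+O(R^3)\quad\text{on }B(y,R).
\end{equation}
For $R=2$, the remainder is also bounded in a H\"older norm and in $W^{2,p}$ for each $p<2$.

Let $L=\{w=0\}\in\supp\mu$. A line that crosses $L$ at $z_0$ contributes $\ell_z\overline{\ell_w}(z-z_0)\log|z-z_0|^2$ to $\Psi_{\bar w}|_L$, up to terms annihilated by $\partial_z^2\partial_{\bar z}$. So \eqref{bal} gives $\partial_z^2\partial_{\bar z}(\Psi_{\bar w}|_L)=0$. This operator is elliptic. By the growth bound, $\Pi_LV|_L$ is a polynomial of degree at most $3$ in $z,\bar z$.

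\parbf{3.B. A tangent field.}
Let $\mathcal W$ be the space of polynomial vector fields of degree at most $4$ whose normal components along all lines have degree at most $3$.

\begin{lemma}
There is $W\in\mathcal W$ such that $U=V-W$ is tangent.
\end{lemma}

\begin{proof}
Consider any continuous field $X$ such that $\xi_L=\Pi_LX|_L$ is a polynomial of degree at most $3$ for each $L\in\supp\mu$. Let $\|X\|_R$ be the supremum of $|\xi_L|$ on $L\cap B_{2R}$, over all $L\in\supp\mu$ that meet $B_R$. We claim that if $\delta$ is small, and $\mu$ is balanced and flat at $(0,1)$, then
\[\inf_{W\in\mathcal W}\|X-W\|_1\le4^{-5}\|X\|_4.\]
This is enough. Indeed, $e(R)=\inf_W\|V-W\|_R$ then satisfies $e(R)\le4^{-5}e(4R)$ for dyadic $R\ge2$, and $e(R)=O(R^4)$. So $e(R)=0$. The minimizing $W$ does not depend on $R$, since it is determined by its values at crossings.

To prove the claim, note that $\Pi_L\Pi_{L'}\Pi_L=(1-s)\Pi_L$, while $\Pi_L\Pi_{L'}(1-\Pi_L)$ integrates to zero by \eqref{bal}. Hence, writing $p=L\cap L'$, for $\varphi\in C_c(B_4)$ we have
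\[\int\varphi(p)\,(1-s)\,\xi_L(p)\,d\mu(L')=\int\varphi(p)\,\Pi_L\xi_{L'}(p)\,d\mu(L').\]
Suppose the claim fails for measures $\mu^j\to\mu_0$ and fields with $\|X^j\|_4=1$. We can assume that the supports converge, and that $\xi^j\mu^j$ converges weakly to $\xi\mu_0$ on the lines that meet $B_4$. The kernels above are bounded, and continuous except at $L'=L$. So if $L_j\in\supp\mu^j$ tend to a line $L$ that meets $B_4$, then every limit $\hat\xi_L$ of the polynomials $\xi^j_{L_j}$ satisfies
\begin{equation}\label{repro}
\hat\xi_L(x)\int s(1-s)\,d\sigma_0=\int s\,\Pi_L\xi_{L'}(x)\,d\sigma_0
\end{equation}
for almost every $x\in L\cap B_4$. The integrals run over the lines $L'$ through $x$. This determines $\hat\xi_L$. It follows that the convergence is locally uniform, that $\hat\xi$ is continuous, and that $\hat\xi=\xi$ almost everywhere. So \eqref{repro} holds for all $x$, with $\xi=\hat\xi$.

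Fix $x$. Describe the lines through $x$ by their unit normals $v$, and put $\zeta(v)=\langle\xi_L(x),v\rangle$. With $\sigma_0$ scaled to mass $1$, equation \eqref{repro} says that $\zeta$ is an eigenfunction, with eigenvalue $\frac16$, of the Hermitian kernel
\[\langle v',v\rangle-\langle v',v\rangle^2\langle v,v'\rangle.\]
Since $\sigma_0$ is a design, this kernel acts as $\frac16$ on the functions $\langle c,v\rangle$ with $c\in\CC^2$. On their orthogonal complement it is nonpositive, because the first term vanishes there and the subtracted term is a positive semidefinite kernel. Hence $\xi_L(x)=\Pi_LW(x)$ for a continuous field $W$ on $B_4$. This holds first for directions in $\supp\sigma_0$, and then for all limit lines by \eqref{repro}.

We have $\partial_u^4\det(u,W)=0$ for a set of $u\in\CC^2$ of positive measure, hence for all $u$. Differentiating this identity with respect to $u$ in a direction $v$ gives $4\partial_v\partial_u^3\det(u,W)+\partial_u^4\det(v,W)=0$. Applying $\partial_u$, we get $\partial_u^5W=0$. So $W\in\mathcal W$ and $\|X^j-W\|_1\to0$, a contradiction.
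\end{proof}

Denote this tangent field by $U_K$. It vanishes at crossings, so \eqref{local} and the choice of $\delta$ give
\begin{equation}\label{growth}
|U_K(x)|\le C(1+|x/K|^3).
\end{equation}

\parbf{3.C. Recovering the measure.}
For a smooth compactly supported function $F$ on lines, let $F^*(x)$ be its average over the lines through $x$. In the chart $w=mz+c$ on lines, such an average has the form
\[\int f(m,w-mz)\,dm=|z|^{-2}\int f\bigl(\tfrac{w-c}z,c\bigr)\,dc.\]
So $\nabla^jF^*=O(|x|^{-2-j})$. We gain one more power of $|x|$ if $F$ has \emph{zero mean}, that is, zero integral over each class of parallel lines. For such $F$, the Fourier slice theorem gives $F(L)=\mathrm{const}\cdot\int_L\Delta F^*$.

By \eqref{four}, the measure $\int\area_L\,d\mu_K$ is a multiple of $\Delta\operatorname{div}U_K$ plus a polynomial. By \eqref{growth}, this polynomial is constant. Integrating by parts, for $F$ with zero mean we get
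\begin{equation}\label{inv}
\mu_K(F)=\mathrm{const}\cdot\int\langle U_K,\nabla\Delta^2F^*\rangle.
\end{equation}
Put $F_R(L)=R^{-2}F(L/R)$. Then $|\mu_K(F_R)|\le C_F(R^{-3}+K^{-3})$.

Taking $R=K$, we see that any limit of the rescalings at $(0,K)$ has the form $\mu_\sigma$. It is balanced and flat, so $\sigma$ is a design. This is the first assertion.

From now on assume $\sigma=\sigma_0$. Let $(\mu,U)$ be a limit of $(\mu_K,U_K)$. The field $U$ is bounded and tangent, and it differs by a polynomial from the field $V$ of $\mu$. We must show that $\mu=\mu_0$.

For arbitrary $F$, the function $F-F_2$ has zero mean. Summing over the dyadic scales between $R$ and $K$ gives
\[|\mu_K(F_R)-\mu_K(F_K)|\le C_F(R^{-3}+K^{-3}\log K).\]
Hence $\mu(F_R)\to\mu_0(F)$ as $R\to\infty$ through powers of two. Apply the limit of \eqref{inv} to $F-F_R$. For every $F$, we obtain
\begin{equation}\label{inv2}
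\mu(F)-\mu_0(F)=\mathrm{const}\cdot\int\langle U,\nabla\Delta^2F^*\rangle.
\end{equation}
It remains to prove that $U=0$.

The curl of $U$ is a polynomial and $U$ is bounded, so the curl vanishes. After changing $\Psi$ by a real polynomial, we have $U=(\Psi_{\bar z},\Psi_{\bar w})$. Now \eqref{four} holds with $\mu-\mu_0$ in place of $\mu$. Indeed, the two sides differ by a polynomial, and both tend weakly to zero under dilations.

\parbf{3.D. The measure does not charge curves.}
Fix any line and take it as $\{w=0\}$. For $\theta\le1\le r$, consider
\[F=(1+|m|^2)^2f(m/\theta,c/r),\]
where $f\ge0$ is a fixed bump function equal to $1$ on the unit bidisk. Then $F^*=\theta^2f^*(\theta z/r,w/r)$ for a fixed function $f^*$ with the decay found above. So $\|\nabla^jF^*\|_{L^1}\le Cr^{4-j}$ for $j\ge3$, and \eqref{inv2} gives
\begin{equation}\label{tube}
\mu\{|m|\le\theta,\ |c|\le r\}\le C(\theta^2r^2+1/r).
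\end{equation}
In particular, \emph{every class of parallel lines has measure zero}.

Next, the averages of $|\nabla U|^2$ over balls of radius $R$ tend to zero uniformly as $R\to\infty$. Suppose not. By the bounds after \eqref{local}, the translates of $(\mu,U)$ are precompact, with $U$ converging locally uniformly and in $W^{1,2}_{\mathrm{loc}}$. Averaging over large balls produces a translation-invariant random pair $(\mu',U')$ with $U'\ne0$ with positive probability. This pair satisfies \eqref{inv2} and \eqref{tube}, and $U'$ is tangent.

The expectation of $\mu'\otimes\mu'$ gives no mass to parallel pairs. Translations act simply transitively on the pairs of lines with two given distinct directions. So this expectation is unchanged when only one of the two lines is translated. It follows that $\mu'(F)-\mu'(\tilde F)$ has zero second moment for each translate $\tilde F$ of each test function $F$. Thus $\mu'$ is almost surely translation-invariant, and $\mu'=\mu_0$ by \eqref{inv2}. Then every point is a crossing and $U'=0$, a contradiction.

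Put $h=\partial_iU^i$, with summation over repeated indices. By \eqref{four},
\[h_{i\bar j}=\pi\int\ell_i\overline{\ell_j}\,\area_L\,d\mu-3\delta_{ij}.\]
Since $\ell_iU^i=0$ on each line of the support,
\[3U^j=-h_{i\bar j}U^i=-\partial_i\partial_{\bar j}(hU^i)+\partial_i(h\,\partial_{\bar j}U^i)+\tfrac12\partial_{\bar j}(h^2).\]
The product rule is justified by mollifying $h$, since $U$ is continuous and lies in $W^{2,p}_{\mathrm{loc}}$ for all $p<2$. The absolute values of the three expressions in brackets have uniformly small averages over large balls. Substitute this formula into \eqref{inv2} and integrate by parts. The term $1/r$ in \eqref{tube} improves to $o(r^{-2})$ as $r\to\infty$, uniformly in $\theta$ and in the line.

Take $r^2=\eps/\theta$, and let $\theta\to0$ and then $\eps\to0$. We find that balls of radius $\theta$ in the space of lines have measure $o(\theta)$, locally uniformly. So Lipschitz curves have measure zero. The points of a closed set at which the tangent cone lies in a real line are covered by countably many Lipschitz curves \cite[15.13]{Mat}. Therefore \emph{at $\mu$-almost every line, $\supp\mu$ has two tangent vectors independent over $\RR$}.

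\parbf{3.E. The field vanishes on the lines.}
For a line $L'=\{\ell=0\}$ that meets a fixed ball, the local $L^1$-norm of $\log|\ell|$ on $L$ is $O(1+|\log\dist(L,L')|)$. By 3.D, these bounds are uniformly $\mu$-integrable. So the restriction of $\nabla U$ to a line is defined, and it depends continuously on the line in $L^1_{\mathrm{loc}}$.

Let $L=\{w=0\}\in\supp\mu$. On $L$, put $\psi=\Psi$, $H=\Psi_{w\bar w}$ and $Y=\psi_{z\bar z}-H$. Then
\begin{equation}\label{online}
H_{z\bar z}=\pi\!\int|\ell_w|^2\delta_{L\cap L'}\,d\mu-1,\qquad
\psi_{z\bar zz\bar z}=\pi\!\int|\ell_z|^2\delta_{L\cap L'}\,d\mu-2.
\end{equation}
The open set $\Omega=\{\psi_{\bar z}\ne0\}$ contains no crossings. So $H_{z\bar z}=Y_{z\bar z}=-1$ on $\Omega$.

A tangent vector to $\supp\mu$ at $L$ is a complex affine function $\tau(z)$. It is a limit of functions $\tau_t$, along a sequence $t\to0$, such that the lines $w=t\tau_t(z)$ lie in $\supp\mu$. On these lines $\Psi_{\bar w}=t\tau_t'\,\Psi_{\bar z}$, and on $L$ we have $\Psi_{\bar w}=0$. Dividing the difference by $t$, we get
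\[H\tau+\Psi_{\bar w\bar w}\bar\tau=\tau'\psi_{\bar z}.\]
Suppose there are two independent tangent vectors $\tau_1,\tau_2$. The function $N=\operatorname{Im}(\tau_1\bar\tau_2)$ is not identically zero, and eliminating $\Psi_{\bar w\bar w}$ gives
\begin{equation}\label{ode}
NH=N_z\psi_{\bar z}.
\end{equation}
We claim that $\Omega$ is empty.

If $N$ is constant, then $H=0$. By \eqref{online}, crossings are dense in $L$, so $\Omega$ is empty. Otherwise, the imaginary part of \eqref{ode} shows that $\psi$, and hence $H$, is a function of $N$. After a motion of $L$ and a scaling of $N$, there are two possibilities.

\medskip\noindent\emph{$N=x=\operatorname{Re}z$.} Here \eqref{ode} gives $Y=xH'$. On $\Omega$ we have $H''=-4$, hence $Y''=-8$. But $Y''=-4$ there, so $\Omega$ is empty.

\medskip\noindent\emph{$N=t-b$, where $t=|z|^2$.} Here $b\ge0$, since $N$ vanishes at the zero of $\tau_1$. Equation \eqref{ode} gives $(t-b)H=t\psi'$ and $Y=(t-b)H'$. On a component of $\Omega$, the equations $(tH')'=(tY')'=-1$ imply
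\[H'=A/t-1,\qquad Ab=0,\]
for a constant $A$. The functions $H$ and $Y$ are radial and their Laplacians are measures, so they are continuous for $t>0$. Also, $|\psi_{\bar z}|=|t-b|\,|H|/\sqrt t$ is bounded, so $H\to0$ as $t\to\infty$.

If $b>0$, then $H\to0$ as $t\to0$ as well. Moreover, $H'=-1$ wherever $H\ne0$ and $t\ne b$. This forces $H=0$.

If $b=0$, then $H$ is $C^1$. On a maximal interval where $(H,H')\ne(0,0)$, we have $H'=A/t-1$ with a single $A$. This interval is bounded, and $H'$ vanishes at each of its positive endpoints. So it is $(0,A)$, and $Y=\max\{A-t,0\}$. Then the circle $t=A$ has positive mass for $Y_{z\bar z}$ and zero mass for $H_{z\bar z}$. By \eqref{online}, the lines with $\ell_w=0$ have positive measure. They are parallel, which contradicts 3.D. So again $H=0$.

\medskip
We have shown that $U=0$ and $H=0$ on almost every line. By continuity, this holds on every line of $\supp\mu$.

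\parbf{3.F. End of the proof.}
It remains to show that the lines of $\supp\mu$ cover $\CC^2$. Otherwise there is an open ball that misses all these lines and touches one of them. Say it touches $L=\{w=0\}$ at the origin. A line that misses the ball and crosses $L$ in the disk $|z|\le\rho$ has $|\ell_z|\le C\rho$. On the other hand, by \eqref{online} and 3.E, the integral of $|\ell_z|^2$ over these lines is positive and equals twice the integral of $|\ell_w|^2$. This is impossible for small $\rho$.

Thus $U=0$, and $\mu=\mu_0$ by \eqref{inv2}. \qed

\section{Problem section}

\emph{Is any smooth metric on $\CP^2$ a limit of nonnegatively curved polyhedral metrics?} The theorem excludes a neighborhood of the Fubini--Study metric. For a general K\"ahler metric, the proof of Lemma~\ref{limit} breaks down, since the limit need not consist of totally geodesic curves.

\medskip
\emph{Does the theorem hold for $\CP^n$ with $n\ge3$?}

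\medskip
\emph{Can a small ball in the Fubini--Study plane be approximated?} Subsection 2.C and Section 3 are local. The equidistribution of directions in 2.A is global, and a local approximation might use only a few directions at each point.

\appendix

\section{The complex structure in a distance chart}

We prove property (c) of 1.B. It suffices to show that, at almost every regular point $x\in B(o,r)$, the numbers $\omega_k(\nabla f_i,\nabla f_j)$ are $C\eps$-close to their values at $o$ in $M$. Indeed, together with (a), this gives $|d\Phi\circ J-i\,d\Phi|\le C\eps$ almost everywhere. This inequality passes to the differential of $\Phi$ on any tangent cone. The differential is homogeneous, so integration along the orbits of $e^{tJ}$ gives (c) with $C\eps$ in place of $\eps$.

We may assume that (a) and (b) hold on $B(o,2r)$. Let $x$ be a regular point where $\Phi$ is differentiable. Put $\rho=\dist_x$ and $X=\rho\nabla\rho$. On the regular part, $\mathrm{Id}-\nabla X$ is a nonnegative matrix-valued measure, and $\omega_k$ is parallel. Hence
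\[|d\iota_X\omega_k-2\omega_k|\le C(4-\operatorname{div}X).\]
This inequality can be tested across the singular set. Indeed, that set has codimension $2$, so it admits cutoff functions whose gradients tend to zero in $L^1$.

Let $f,g$ be two of the functions $f_j-f_j(x)$, and put $\Omega=df\wedge dg\wedge\omega_k$. Fix a smooth nonincreasing cutoff $\chi_1$, equal to $1$ near $0$ and to $0$ on $[1,\infty)$. Put $\chi=\chi_1(\rho/t)$ and
\[A(t)=t^{-4}\int\chi\,\Omega,\qquad v(t)=t^{-4}\int\chi.\]
Then $-t^5A'=\int(4\chi+X\chi)\,\Omega$ and $-t^5v'=\int(4\chi+X\chi)\ge0$. Further,
\[(X\chi)\,\Omega=(Xf)\,d\chi\wedge dg\wedge\omega_k-(Xg)\,d\chi\wedge df\wedge\omega_k+d\chi\wedge df\wedge dg\wedge\iota_X\omega_k.\]
Replace $Xf$ by $f$ and $Xg$ by $g$, integrate by parts, and replace $d\iota_X\omega_k$ by $2\omega_k$. The three terms then give $-\int\chi\Omega$, $-\int\chi\Omega$ and $-2\int\chi\Omega$. Only the errors remain:
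\[|A'(t)|\le Ct^{-6}\int_{B(x,t)}\bigl(|Xf-f|+|Xg-g|\bigr)-Cv'(t).\]

Along a shortest path from $x$, the integral of $|Xf-f|/\rho^2$ is the variation of $f/\rho$. By (b), the functions $(E-E(x)\pm f)/\rho-C\rho$ are nonincreasing. So by (a), this variation is at most $C\eps$. Also, $v(0)-v(r)\le\eps$ for small $r$ and large $k$. Integrating in polar coordinates, we get $|A(r)-A(0)|\le C\eps$.

Finally, $A(0)=v(0)\,\omega_k(\nabla f,\nabla g)(x)$. The value $A(r)$ converges, uniformly in $x$, to the corresponding integral on $M$, because $\omega_k$ and the differentials of distance functions converge in $L^2$. This proves the assertion. \qed

\section{Proof of the crossing lemma}

By a partition of unity, we can work in a chart as in 1.B, with $\eps$ arbitrarily small. Let $Z$ be the union of the products $D\times D'$ of normalized components of the two families, taken with weights $b_Db'_{D'}$. Put
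\[\Theta(x,x')=\Phi(x)-\Phi(x').\]
The \emph{label} of $(x,x')$ is $(x,n(x),n(x'),\theta)$, where $\theta=\Theta/|\Theta|$.

We allow $G$ to depend on $\theta$ as well. We assume that the directions $n$, $n'$ and $\CC\theta$ are pairwise separated on its support, and we prove the lemma with $G$ replaced by its average over $\theta$. This is enough, since every original test function is such an average. Constants below depend on the separation. Let $B_t$ be the ball of radius $t$ in $\CC^2$, and put
\[I_k(t)=\frac1{|B_t|}\int_{Z\cap\{|\Theta|<t\}}G\cdot s(n,n').\]

\parbf{The two ends.}
Let $k\to\infty$ and then $t\to0$. By Lemma~\ref{limit}, $I_k(t)$ approaches the right side of the crossing lemma, up to an error that vanishes with $\eps$.

Now fix a large $k$ and let $t\to0$. Only pairs near a common vertex contribute, and there $\Phi$ can be replaced by its differential. The measure on each orbit is invariant, so we may average both factors over the rotations $e^{\alpha J}$ with $0\le\alpha\le2\pi$. By (c), this replaces the two branches by pairs of lines through the origin, distributed as $\nu_\beta\otimes\nu_{\beta'}$. For a pair of lines, the integral is the average of $G$ over $\theta$. So $I_k(t)$ approaches the left side. The error vanishes with $\eps$, relative to the total weight of the labels near $\supp G$.

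It remains to compare different values of $t$, uniformly in $k$.

\parbf{Local structure.}
Consider a small flat disk in $D$. By (a) and (b), the derivative of $\Phi$ varies by at most $C\eps$ along each segment. So $\Phi$ differs from an affine map by at most $C\eps$ times the radius. By (b) again, its differential is $C\eps$-close to a constant on a smaller disk.

Hence, near a pair of non-vertices with separated directions, $\Theta$ is a bi-Lipschitz homeomorphism with Jacobian $s(n,n')+O(\eps)$. By the area formula, up to a relative error $O(\eps)$, the number $I_k(t)$ is the average over $y\in B_t$ of the weighted sum of $G$ over $\Theta^{-1}(y)$.

\parbf{Lifting rays.}
For almost every unit vector $\theta$, the open ray in the direction $\theta$ misses the images of all pairs that contain a vertex, since these images are two-dimensional. Lift a segment of such a ray to a Lipschitz curve $\gamma(t)=(x(t),x'(t))$ with $\Theta(\gamma(t))=t\theta$, starting from a separated label. We claim that both directions stay $C\eps$-close to their initial values.

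Put $\hat E(x,x')=E(x)+E(x')$. For small $h$, let $\bar\gamma$ be the midpoint of $\gamma(t\pm h)$ in the flat manifold $Z$. Define
\[d=2\hat E(\bar\gamma)-\hat E(\gamma(t+h))-\hat E(\gamma(t-h))+Ch^2.\]
By (b), $d\ge0$, and the corresponding second differences of $\Phi(x)$ and $\Phi(x')$ are at most $Cd$ in norm. Since $\Theta\circ\gamma$ is affine, we get $|\Theta(\bar\gamma)-\Theta(\gamma(t))|\le Cd$. Hence $|\bar\gamma-\gamma(t)|\le Cd$.

Now replace $\bar\gamma$ by $\gamma(t)$. The second differences of $\Phi(x)$ and $\Phi(x')$ remain at most $Cd$. The expression for $d$ changes by at most $C\eps d\le d/2$, because $E$ is $\eps$-Lipschitz. Therefore the functions
\[C_1\bigl(\hat E(\gamma(t))-C_2t^2\bigr)\pm f_j(x(t))\]
are concave, and so are those with $x'$ in place of $x$. The derivative of the first summand is $O(\eps)$. So the velocities of $\Phi(x(t))$ and $\Phi(x'(t))$ vary by at most $C\eps$.

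These velocities are bounded away from zero, since their difference $\theta$ is separated from both directions. So they determine $n(x(t))$ and $n(x'(t))$ up to $C\eps$. This proves the claim. It also shows that the label stays separated, so the lift extends over the whole segment.

Thus, for $0<t'<t$, lifting matches the points of $\Theta^{-1}(t\theta)$ and $\Theta^{-1}(t'\theta)$ that have separated labels. It preserves the weights, changes directions by at most $C\eps$, and changes positions by at most $Ct$. Applying this to a nonnegative test function with slightly larger support, we bound the total weight of the labels near $\supp G$, uniformly in $t'$ and $k$. Applying it to $G$, we see that $I_k(t)-I_k(t')$ is small, uniformly in $t'$ and $k$, when $\eps$ and then $t$ are small. The lemma follows. \qed

\end{document}
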